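\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vr}{\varrho}
\DeclareMathOperator{\supp}{supp}

\title{The endpoint $L^p$ estimate of the maximal Schr\"odinger operator in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
For every $n\ge3$ we prove that the maximal Schr\"odinger operator at unit frequency maps $L^2(\R^n)$ to $L^p(\R^n)$ in the whole range allowed by the examples of Du, Kim, Wang and Zhang. The critical exponent is included and there is no $\eps$-loss.
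\end{abstract}
\maketitle

\section{Introduction}

Write
$$
e^{it\Delta}f(x)=(2\pi)^{-n}\int e^{i(x\cdot\xi+t|\xi|^2)}\hat f(\xi)\,d\xi .
$$
Carleson \cite{Ca} asked how much Sobolev regularity forces $e^{it\Delta}f\to f$ almost everywhere. The threshold is $\frac n{2(n+1)}$ \cite{Ca,DK,Bo16,DGL,DZ}, and convergence at the threshold for $n\ge3$ is the subject of the recent preprint \cite{OAI}. A closely related problem is to find all $p$ for which
\begin{equation}\label{eq:local}
\Big\|\sup_{0<t\le R}|e^{it\Delta}f|\Big\|_{L^p(B^n(0,R))}\le C_\eps R^\eps\|f\|_2,\qquad \supp\hat f\subset B^n(0,1).
\end{equation}
The answer is $p\ge4$ for $n=1$ \cite{KPV} and $p\ge3$ for $n=2$ \cite{DGL}. For $n\ge3$, Du, Kim, Wang and Zhang \cite{DKWZ} showed that \eqref{eq:local} requires
$$
p\ge p_{ness}:=\max_{1\le m\le n}\Big(2+\frac4{n-1+m+n/m}\Big).
$$
After work of Wu \cite{Wu} and of Cao, Miao and Wang \cite{CMW}, the best sufficient condition is that of Du and Li \cite{DL}, which builds on \cite{DLWZ}. It reads $p\ge p_{DL}$ for a recursively defined $p_{DL}>p_{ness}$. Lin \cite{Lin} removed the factor $R^\eps$ when $p>p_{DL}$. We close the gap, and we remove the loss at the critical exponent itself.

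\begin{thm}\label{thm:main}
Let $n\ge3$ and $p\ge p_{ness}$. For all $f\in L^2$ with $\supp\hat f\subset B^n(0,1)$,
$$
\Big\|\sup_{t\in\R}|e^{it\Delta}f|\Big\|_{L^p(\R^n)}\le C_n\|f\|_2 .
$$
\end{thm}

By \cite{DKWZ} this fails for every smaller $p$.

\begin{table}[h]
\begin{tabular}{|c|c|c|c|c|c|c|}\hline
$n$&3&4&5&6&7&8\\\hline
$p_{DL}$&2.7429&2.5959&2.5003&2.4340&2.3837&2.3446\\\hline
$p_{ness}$&30/11&18/7&42/17&12/5&40/17&44/19\\
&2.7273&2.5714&2.4706&2.4000&2.3529&2.3158\\\hline
\end{tabular}
\medskip
\caption{The exponent of \cite{DL} and the sharp exponent.}
\end{table}

\subsection{A weighted version}
Let $Ef(x,t)=\int e^{i(x\cdot\xi+t|\xi|^2)}f(\xi)\,d\xi$. Call a measure $\mu$ on $\R^{n+1}$ \emph{$n$-dimensional} if $\mu(B_r)\le r^n$ for all balls of radius $r\ge1$.

\begin{thm}\label{thm:ext}
Let $n\ge3$ and $p\ge p_{ness}$. For every $n$-dimensional $\mu$ and every $f\in L^2(B^n(0,1))$,
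$$
\|Ef\|_{L^p(d\mu)}\le C_n\|f\|_2 .
$$
\end{thm}

Theorem \ref{thm:main} follows by pushing Lebesgue measure forward under $x\mapsto(x,t(x))$. Since $\|Ef\|_\infty\lesssim\|f\|_2$, we take $p=p_{ness}$ from now on.

\subsection{Sketch of the proof}
We first prove the estimate with an $\eps$-loss, together with an inverse theorem: there is a power gain unless $\mu$ has a large part that is sparsely distributed in a flat slab. To do so we follow a significant wave packet from a point of $\supp\mu$ through all scales. This produces a random point on a random line. Its entropies obey linear inequalities, from which $p_{ness}$ can be computed. In the case of equality, Bourgain's projection theorem leaves only the multiscale profile of the examples in \cite{DKWZ}, and multilinear Kakeya then produces the slab.

Inside a slab we prove a lossless estimate directly. At small scales a $TT^*$ argument is sharp, because $\mu$ is sparse. At intermediate scales the energy density hardly varies along the slab. At large scales the energy moves along lines in the slab, while the normal variables obey a Schr\"odinger equation in fewer dimensions, for which the required estimate is subcritical.

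Several ideas are borrowed. The decomposition in Subsection \ref{sec:path} is a form of the broad--narrow analysis of Bourgain and Guth \cite{BG}, used for this problem in \cite{DZ,DLWZ}. Lemma \ref{lem:main} combines entropy versions of ball inflation \cite{BD} and transverse equidistribution \cite{Gu18}. Passing to Lipschitz profiles is familiar from \cite{KS}. Section \ref{sec:flat} uses the Hal\'asz--Montgomery method as in \cite{Bo93}, and velocity averaging with truncation \cite{GLPS,GS}. The closest endpoint argument is \cite{OAI}. It concerns a different estimate, but also uses information inequalities, a projection theorem and a reduction to flat plates.

\subsection{Organization of the paper}
Section \ref{sec:prelim} states the two main propositions and the tools we quote. Section \ref{sec:reduction} deduces Theorem \ref{thm:ext}. The first proposition is proved in Sections \ref{sec:entropy} and \ref{sec:extremal}, the second in Section \ref{sec:flat}.

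\subsection{List of notation}
We write $A\lessapprox B$ for a bound that loses an arbitrarily small power of the large parameter, and $N_rA$ for the $r$-neighborhood of $A$. All frequency supports lie in a fixed ball, and $f_\theta=f1_\theta$. The adjoint $E^*$ includes a fixed smooth frequency cutoff. Side lengths are rounded to powers of two. An error is \emph{negligible} if it is smaller than a sufficiently large negative power of the large parameter; such errors are not displayed. A constant factor in the ball condition is always harmless.

\section{Preliminaries}\label{sec:prelim}

\subsection{Exponents and flat measures}
For $n\ge1$ put
$$
\Gamma=\Gamma_n=\min_{m\ge1}\frac{(n+m)(m+1)}{2m},\qquad \beta=\frac1\Gamma,\qquad p(n)=\frac{2\Gamma_n}{\Gamma_n-1}.
$$
Thus $p=p(n)$ and $1-2/p=\beta$. The minimum is attained exactly when $m(m-1)\le n\le m(m+1)$; we call these one or two integers \emph{optimal}. For $n\ge3$ and optimal $m$, write
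$$
k=m-1,\quad d=n-k,\quad q=\frac{2(k+2)}k,\quad M_R=R^{\frac{n+m}2},\quad K_R=R^{\frac1{2(m+1)}}.
$$
Then $k\ge1$, $d\ge2$, and
\begin{equation}\label{eq:num}
m+1<\Gamma<n+1,\qquad \frac{d+2}2\le\Gamma-k<\Gamma_d,\qquad \beta<1-\frac{p(k)}q .
\end{equation}
Indeed, $\Gamma-k=\frac{d+2}2+\frac12(\frac nm-k)$, and testing $\Gamma_n$ with an integer $m'\ge2$ that is optimal for $d$ gives $\Gamma_n<\Gamma_d+k$. Also $\Gamma_k\ge\frac{k+3}2$, so $1-p(k)/q\ge\frac2{(k+1)(k+2)}\ge\beta$. Here the first inequality is strict for $k\ge2$ and the second for $k=1$.

Let $\Xi\subset\R^n$ be an affine $k$-plane meeting the frequency ball. An \emph{$(R,\eta)$-slab} for $\Xi$ is the intersection of a ball of radius $R^{1+\eta}$ with the $R^{1/2+\eta}$-neighborhood of a translate of $\operatorname{span}\{(-2\xi,1):\xi\in\Xi\}$. A measure is \emph{$(R,\eta)$-flat} if it is supported in such a slab and
\begin{equation}\label{eq:sparse}
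\mu(B_r)\le R^\eta r^d(1+r/K_R)^k,\qquad 1\le r\le K_R^2 .
\end{equation}

\begin{prop}\label{prop:A}
Let $\mu$ be $n$-dimensional with mass at most $M\ge1$, and let $\|f\|_2=1$.

\emph{(a)} Let $n\ge1$ and $\Lambda\ge1$. If unit cubes have mass $O(1/\Lambda)$, then
$$
\int|Ef|^2d\mu\le C_\eps(M\Lambda)^\eps M^{\beta}\Lambda^{1-(n+1)\beta}.
$$

\emph{(b)} Let $n\ge3$, and consider a sequence with $M\to\infty$ and $\int|Ef|^2d\mu\ge M^{\beta-o(1)}$. Along a subsequence there are an optimal $m$ and sets $X$ such that $\mu(X)\ge M^{1-o(1)}$ and $\mu|_X$ is $(R,o(1))$-flat for some $\Xi$, where $M_R=M$. Moreover, for fixed $\eps>0$, the set $\supp f\cap N_{R^{-1/2+\eps}}\Xi$ is eventually not within $R^{-\eps}$ of any $(k-1)$-plane.
\end{prop}

\begin{prop}\label{prop:B}
Let $n\ge3$ and let $m$ be optimal. There is $\eta_0>0$ with the following property. Let $\mu$ be $n$-dimensional, supported in a time interval of length $R^{1+\eta_0}$, and a sum of at most $R^{\eta_0}$ measures that are $(R,\eta_0)$-flat for the same $\Xi$. If $\|f\|_2=1$, $\supp f\subset N_{R^{-1/2+\eta_0}}\Xi$ and $0\le h\le M_R^{-1/p'}$, then
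$$
\int|Ef|\,h\,d\mu\lesssim\|h\|_{L^{p'}(d\mu)}+R^{-\eta_0}.
$$
\end{prop}

\subsection{Quoted estimates}
We use the Strichartz estimate $\|Ef\|_{2(n+2)/n}\lesssim\|f\|_2$ and Tao's bilinear estimate \cite{Tao}: if the supports are separated by $\sim1$ and $s>\frac{n+3}{n+1}$, then $\|Ef_1Ef_2\|_s\lesssim\|f_1\|_2\|f_2\|_2$. We also use three further theorems.

\begin{thm}[Multilinear Kakeya \cite{Gu10}, {\cite[Theorem 1]{CV}}]\label{thm:kak}
For tubes $T$ of unit radius with directions $e_T$ in a Euclidean space of dimension at least $j+1\ge2$, and weights $H_T\ge0$,
$$
\int\Big(\sum_{T_0,\dots,T_j}|e_{T_0}\wedge\dots\wedge e_{T_j}|\prod_iH_{T_i}1_{T_i}\Big)^{1/j}\lesssim\Big(\sum_TH_T\Big)^{(j+1)/j}.
$$
\end{thm}

\begin{thm}[Refined decoupling {\cite[Theorem 4.2]{GIOW}}]\label{thm:dec}
Let $f=\sum f_T$ be the wave packet decomposition on a strip $\R^k\times I$, and put
$\gamma(z)=|I|^{-k/2}\sum_T\|f_T\|_2^2\,(1+|I|^{-1/2}\operatorname{dist}(z,T))^{-C}$, with $C$ large. For $q=2(k+2)/k$,
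$$
\int_{\R^k\times I}|Ef|^q\gamma^{1-q/2}\le C_\eps|I|^{1+\eps}\|f\|_2^2 .
$$
\end{thm}

This weighted form follows by pigeonholing; a full proof is in \cite[Section 2]{OAI}.

\begin{thm}[Projection theorem \cite{Bo10}, {\cite[Theorem 1]{He}}]\label{thm:proj}
For $c>0$ there is $\eps>0$ such that the following holds for small $\vr$. Let $A$ be a set of at most $\vr^{c-2}$ squares of side $\vr$ in a bounded part of $\R^2$, and let $\nu$ be a probability measure on a bounded interval. Suppose that balls of radius $r\ge\vr$ carry at most a fraction $\vr^{-\eps}r^c$ of $A$, and of $\nu$. Then for some $v\in\supp\nu$, the image under $\zeta\mapsto\zeta_2+v\zeta_1$ of every $A'\subset A$ with $\#A'\ge\vr^\eps\#A$ meets at least $\vr^{-\eps}(\#A)^{1/2}$ intervals of the $\vr$-grid.
\end{thm}

\subsection{Entropy}\label{sec:ent}
In Sections \ref{sec:entropy} and \ref{sec:extremal}, $P\to\infty$ and logarithms have base $P$. Limits are taken along a fixed free ultrafilter. Shannon entropy and mutual information are denoted by $H$ and $I$. Random variables take at most $P^{O(1)}$ values, and ``$A$ determines $B$'' allows $O(1)$ possibilities for $B$.

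A probability measure is \emph{regular} for a finite family of variables if, for every tuple from the family, all attained values have the same probability up to $(\log P)^{C}$. Here $C$ depends on the size of the family. One can achieve this by conditioning on an event of probability $(\log P)^{-C}$. First pigeonhole the probabilities of the atoms. Then repeatedly delete every atom that has kept less than a $(\log P)^{-C'}$ share of its probability, with $C'$ large.

For a regular $\PP$, all attained conditional probabilities $\PP(A\mid B)$ equal $P^{-H(A|B)}$ up to logarithms. Hence, if $\QQ\le P^\eps\PP$, then up to $O(\log\log P)$,
\begin{equation}\label{eq:stable}
H_\QQ(A\mid B)\le H_\PP(A\mid B),\qquad H_\QQ(A)\ge H_\PP(A)-\eps .
\end{equation}
In particular, along a chain of successively finer variables the conditional entropies can only drop, and the drops add up to at most $\eps$.

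\section{Proof of Theorem \ref{thm:ext}}\label{sec:reduction}

We assume Propositions \ref{prop:A} and \ref{prop:B}.

\begin{lem}\label{lem:decomp}
Let $\mu$ be $n$-dimensional, $n\ge3$.

\emph{(i)} For $\eta>0$ there is $c>0$ such that, if $\mu$ has mass at most $M$ and $M$ is large, then $\R^{n+1}$ splits into a set $X_0$ with $\int_{X_0}|Ef|^2d\mu\le M^{\beta-c}\|f\|_2^2$ for all $f$, and at most $M^\eta$ sets on each of which $\mu$ is $(R,\eta)$-flat for some optimal $m$, with $M_R=M$.

\emph{(ii)} For $\eps>0$ there is $c>0$ with the following property. If $\mu$ is supported in an $(R,c)$-slab for $\Xi$, and $\supp f\cap N_{R^{-1/2+\eps}}\Xi$ is within $R^{-\eps}$ of a $(k-1)$-plane, then $\int|Ef|^2d\mu\lesssim R^{-c}M_R^\beta\|f\|_2^2$.
\end{lem}

\begin{proof}
For (i), Proposition \ref{prop:A}(b) shows that for small $c$ we can remove a flat piece of mass $M^{1-\eta}$ as long as the bound fails.

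If (ii) fails, Proposition \ref{prop:A}(b) gives a second slab, with parameters $m',R',\Xi'$, sharing mass $M_R^{1-o(1)}$ with the first. If $m'=m+1$, the part of the first slab in a ball of radius $R'$ has mass $\lessapprox(R'/R)^mM_R$, which is too small. The case $m'=m-1$ is symmetric. So $m'=m$, and the slabs share $R^{m/2-o(1)}$ cubes of side $R^{1/2}$. Hence $\Xi'$ is within $R^{-1/2+o(1)}$ of $\Xi$, contradicting the last assertion of Proposition \ref{prop:A}(b).
\end{proof}

Let $\|h\|_{L^{p'}(d\mu)}=1$. We must show $\|E^*(h\mu)\|_2\lesssim1$. As in \cite{KT}, write $h=\sum_{j\in\Z}h_j$ with disjoint supports, where $\mu(\supp h_j)\le2^j$, $|h_j|\le c_j2^{-j/p'}$ and $\sum c_j^{p'}\lesssim1$. Choose $\eps\ll\eta_0$, let $c$ be given by Lemma \ref{lem:decomp}(ii), and choose $\eta\ll\min(c,\eps)$.

The terms with $j\le C$ are summable in $L^1(d\mu)$. For larger $j$ apply Lemma \ref{lem:decomp}(i) on $\supp h_j$. Since $1/p'=(1+\beta)/2$, the sets $X_0$ contribute a geometric series. It remains to treat the flat pieces belonging to one optimal $m$.

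Group the indices into windows $W=[J,(1+\eta)J)$, and put $c_W=(\sum_{j\in W}c_j^{p'})^{1/p'}$. Fix $W$, normalize $c_W=1$, and define $R$ by $M_R=2^J$. There are at most $R^{C\eta}$ pieces $X_\nu$, each $(R,C\eta)$-flat for a plane $\Xi_\nu$. The functions $\phi_\nu=E^*(h1_{X_\nu}\mu)$ have norm at most $R^{C\eta}$, by Proposition \ref{prop:A}(a). Let $\chi_\nu$ be a smooth cutoff equal to $1$ on $N_{R^{-1/2+\eps}}\Xi_\nu$ and supported in twice this neighborhood. By Lemma \ref{lem:decomp}(ii), replacing $\sum\phi_\nu$ by $\psi_W=\sum\chi_\nu\phi_\nu$ costs a negative power of $R$.

Sort the pieces into cells according to $\Xi_\nu$ at precision $R^{-1/2+3\eps}$, and according to their time at precision $R^{1+10\eps}$. For pieces in non-neighboring cells, $|\langle\chi_\nu\phi_\nu,\chi_{\nu'}\phi_{\nu'}\rangle|\le R^{C\eta-\min(c,\eps)}$. There are two cases.
\begin{itemize}
\item If the planes are far apart, the common support is within $R^{-\eps}$ of a $(k-1)$-plane, and Lemma \ref{lem:decomp}(ii) applies.
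\item Otherwise the times are far apart. At its own time, each wave is confined to a ball of radius $R^{1/2+4\eps}$ in the $d$ variables normal to $\Xi_\nu$. The dispersive estimate in these variables gains $(R^{1+8\eps}/R^{1+10\eps})^{d/2}$.
\end{itemize}
Proposition \ref{prop:B} applies within each cell. As $p'\le2$, we obtain $\|\psi_W\|_2\lesssim c_W$.

Finally, $|\psi_W|\lesssim2^{2J}c_W$, and $\psi_W$ is supported on a set of measure at most $R^{-1/2}$. So $|\langle\psi_W,\psi_{W'}\rangle|\lesssim2^{-J'/C}c_Wc_{W'}$ if $J'\ge CJ$. Only $O(1)$ windows have $J\le J'<CJ$. Therefore $\|\sum\psi_W\|_2^2\lesssim\sum c_W^2\lesssim1$. \qed

\section{Wave Packets and Entropy}\label{sec:entropy}

\subsection{The setup}
Consider a sequence that either violates Proposition \ref{prop:A}(a) by a fixed power, or is as in (b) with $\Lambda=1$. Put $P=2M\Lambda$.

By the Strichartz estimate we may discard unit cubes of mass below $P^{-C}$. The remaining cubes form clusters of polynomial diameter at mutual distance at least $P^{C'}$. Let $\chi$ be a smooth majorant of $1_{\supp f}$ at scale $1/P$. The kernel $E(\chi^2)$ is $O(P^C|z|^{-n/2})$. So for large $C'$, the norm of $g\mapsto E(\chi g)$ into $L^2(d\mu)$ is attained on a single cluster up to a negligible error. We pass to that cluster. This changes $f$, but enlarges its support by only $O(1/P)$.

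After translating and pigeonholing, $f$ is supported in a dyadic unit cube $\theta_0$, and there is a set $X$ of unit cubes in $[0,P^{S/3}]^{n+1}$, with $S$ fixed, such that each has mass $\sim P^{-\gamma}$, $\sup|Ef|\sim\lambda$ on each, and
\begin{equation}\label{eq:setup}
\int|Ef|^2d\mu\lessapprox\lambda^2P^{-\gamma}\#X,\qquad P^{-\gamma}\#X\lesssim M,\qquad P^{\gamma}\gtrsim\Lambda .
\end{equation}
We write $\gamma$ also for its limit, and put $H_*=\lim\log\#X$.

\subsection{A random wave packet}\label{sec:path}
Let $N\to\infty$ slowly, and let $K=P^\delta$ be a power of two with $2N\delta\to S$. A \emph{cap} of level $i$ is a dyadic cube $\theta$ of side $K^{-i}$, with center $c(\theta)$. A \emph{tile} is a set $T=\{t\in I,\ x+2tc(\theta)\in Q\}$, labelled by $\theta$, where $I$ and $Q$ are dyadic with sides $K^{2i}$ and $K^i$. Its \emph{block} is obtained by enlarging $Q$ to the dyadic cube of side $K^{i+1}$. Let $d_T$ be the distance to $T$ in the coordinates where $T$ is a unit cube, and put
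$$
\|u\|_T=\sup|u|(1+d_T)^{-10n(N+1-i)},\qquad \alpha(T)=\|Ef_\theta\|_T .
$$

Fix constants $A_0\gg\dots\gg A_n\gg1$ and a block with cap $\theta$. Sort the $K^n$ subcaps by the dyadic size of $\alpha$ on their tiles through the center of the block, dropping negligible sizes. Split each group into \emph{classes} $\Theta$, each with a $j$-plane $W$, such that after rescaling $\theta$ to unit size:
\begin{equation}\label{eq:class}
\begin{gathered}
\Theta\subset N_{2A_j/K}W,\text{ and if $j\ge1$, at most a fraction $K^{-1/N^2}$ of $\Theta$}\\
\text{meets the $A_{j-1}/K$-neighborhood of any $(j-1)$-plane.}
\end{gathered}
\end{equation}
To do this, start with $j=n$, remove offending neighborhoods one at a time, and recurse on each removed set. There are $K^{O(1/N^2)}$ classes in a block.

Choose $z=(x,t)$ uniformly among the centers of the cubes in $X$. Given $\theta_i$, let $T_i$ be its tile containing $z$, and $\mathsf B_i$ the block of $T_i$. Let $\Theta_i$ be the class that maximizes $\|\sum_{\theta\in\Theta_i}Ef_\theta\|_{T_i}$, with plane $W_i$ of dimension $j_i$. Choose $\theta_{i+1}$ uniformly in $\Theta_i$. Finally put $\xi=c(\theta_N)$. Cut $\mathsf B_i$ into plates parallel to $W_i^\perp$, one tile thick, and let $\mathsf A_i$ record $\mathsf B_i$, $\Theta_i$ and the plate of $T_i$.

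Pigeonhole so that $j_i$ is deterministic, and so are $\alpha(T_i)$ and $\#\Theta_i$ up to a factor $2$. Then regularize, for these variables and for the cells defined below. Call the resulting law $\PP$. Write $\doteq$ for equality up to $O(N^{-2})$, and put
$$
u_i=\log\#\Theta_i,\quad \tau_i=H(\mathsf B_i\mid T_{i+1}),\quad \nu_i=H(T_i\mid\mathsf B_i),\quad y_i=H(T_i\mid\mathsf A_i).
$$
Note that $\tau_i$ is the entropy of the time interval of $T_i$ given $T_{i+1}$. By construction, both $H(\theta_{i+1}\mid z,\theta_i)$ and $H(\theta_{i+1}\mid\mathsf B_i)$ equal $u_i+O(N^{-3})$. Summing over the later levels gives
\begin{equation}\label{eq:markov}
I(z;\xi\mid\mathsf B_i)\doteq0,\qquad H(z\mid T_{i+1})-H(z\mid T_i)\doteq\tau_i+\nu_i .
\end{equation}
In particular, further conditioning on $\xi$ does not affect $\tau_i,\nu_i,y_i$.

\begin{lem}\label{lem:energy}
Let $g_i=\tau_i+\min\{y_i-(n-j_i)\delta,\ \nu_i+u_i-n\delta\}$. Then $\log(\lambda^2\#X)\le\sum_ig_i+o(1)$.
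\end{lem}

\begin{proof}
Put $\alpha_i=\log\alpha(T_i)^2$. The following inequalities hold up to $O(N^{-2})$. The triangle inequality gives $\alpha_i\le\alpha_{i+1}+2u_i$.

Next fix a block and a class. By \eqref{eq:class}, the modulus of $\sum_{\theta\in\Theta}Ef_\theta$ is locally constant on the plates. A plate has the volume of $K^{n-j_i}$ tiles, and $P^{y_i}$ of its tiles occur as $T_i$. So $L^2$ orthogonality on the block gives
$$
\alpha_i+\nu_i\le y_i-(n-j_i)\delta+n\delta+u_i+\alpha_{i+1}.
$$
The decreasing exponents in $\|\cdot\|_T$ absorb the tails.

Since $H(T_i)\doteq H(\mathsf B_i)+\nu_i$ and $H(T_{i+1})+\tau_i\doteq H(\mathsf B_i)+u_i$, the quantity $\mathcal E_i=\alpha_i+ni\delta+H(T_i)$ satisfies $\mathcal E_i-\mathcal E_{i+1}\le g_i$. Now $\mathcal E_0\ge\log(\lambda^2\#X)$. Also $\mathcal E_N\le0$ by Plancherel, because all $T_N$ have the same time interval.
\end{proof}

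\subsection{Profiles}
Scales $a,s,b$ are rounded to multiples of $\delta$. Let $\xi_s$ be the dyadic $P^{-s}$-cube containing $\xi$, and $t_b$ the dyadic $P^b$-interval containing $t$. Let $x_{a,s}$ be the point $x+2(t-t')\xi$ at precision $P^a$, where $t'$ is the left endpoint of $t_{a+s}$. The \emph{cell}
$$
C(a,s)=(\xi_s,\ t_{a+s},\ x_{a,s})
$$
describes a tube of width $P^a$ and length $P^{a+s}$ around the random line. It is determined by $(z,\xi_s)$ and becomes coarser as $a$ grows. The tile $T_i$ is equivalent to $C(i\delta,i\delta)$.

Define Lipschitz functions $F,Z,U,h$ and a density $\vp$ by
\begin{gather*}
F(b)=\lim\sum_{2i\delta<b}g_i,\qquad \int_0^b\vp=\lim\sum_{2i\delta<b}\tau_i,\qquad U(s)=\lim H(\xi_s\mid z),\\
Z(a)=\lim H(z\mid C(a,a)),\qquad h(a)=\lim H(z\mid C(a,0)).
\end{gather*}
Then $0\le\vp\le1$ and $\vp=0$ beyond $S/2$. From the definition of $g_i$, \eqref{eq:markov} and the ball condition,
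\begin{equation}\label{eq:basic}
F'\le\vp,\qquad U'(a)\ge n+2F'(2a)-Z'(a),\qquad h(a)\le na+\gamma .
\end{equation}

We must also account for dependence between position and direction. For fixed $\sigma>0$ and $b\ge a$, let
$$
I_\sigma(a)=\sum_sI(z;\xi_{s+\sigma}\mid C(a,s)),\qquad
L_\sigma(a,b)=\sum_sH(t_{\max(b,a+s)}\mid C(a,s+\sigma)),
$$
where $s$ runs over $\sigma\Z\cap[0,a)$. The function $I_\sigma$ is nondecreasing. Passing from $C(a,s)$ to $C(a,s+\sigma)$ reveals $\xi_{s+\sigma}$ and forgets $t_{a+s}$. So the chain rule gives
$$
H(z\mid C(a,a))+I_\sigma(a)=H(z\mid C(a,0))+L_\sigma(a,a)+O(\sigma).
$$
Let $P\to\infty$ and then $\sigma\to0$. The left side tends to a function $Y(a)$ with $Y-Z$ nondecreasing, and $L_\sigma(a,b)$ tends to $\int_b^{2a}\vp_a$ for a density $\vp_a$. We have $\vp\le\vp_a\le1$, since $\xi$ and $C(b/2,b/2)$ determine $C(a,s+\sigma)$ when $b\le\min(2a,a+s+\sigma)$. Set $\vp_a=\vp$ beyond $2a$. Then $\vp_a=0$ beyond $S/2$, and
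\begin{equation}\label{eq:Y}
Y(a)=h(a)+\int_a^{2a}\vp_a,\qquad Y(0)=0,\qquad Y(S/2)=H_* .
\end{equation}

\subsection{Branches}
For each $i$, sample $n$ further copies $\xi^{i,l}$ of $\xi$, independently given $(z,\theta_i)$. Each $(z,\xi^{i,l})$ has law $\PP$. Put $\Delta^{i,l}=K^i(\xi-\xi^{i,l})$.

By \eqref{eq:class}, the following holds for all $i$ with probability $1-o(1)$: each vertex of the simplex $0,\Delta^{i,1},\dots,\Delta^{i,j_i}$ is at distance at least $A_{j_i-1}/K$ from the plane of the opposite face. The span of this simplex is then within a small constant angle of the direction of $W_i$. Pigeonhole further, so that the size of every wedge product of the $\Delta^{i,l}$ is known up to a factor $2$, or is known to be below $1/P$. Call this event $\Omega$. Its probability is at least $(\log P)^{-C_N}$.

A \emph{branch} is a sequence $\Delta=\Delta^{i,l}$, with $(i,l)$ depending on $P$. Its \emph{scale} is $\lim i\delta$. Branches are \emph{independent} if their wedge product has size $P^{-o(1)}$ on $\Omega$. This is linear independence over the residue field of the ring of sequences bounded by $P^{o(1)}$, so ranks and bases behave as usual. A branch that depends on an independent family lies within $P^{-c}$ of its span, for some $c>0$. By considering the worst index for each $P$, we see that $c$ is uniform whenever all branches with scale in a compact interval are dependent.

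Let $k(s)$ be the rank of the branches of scale at most $s$. Write $Y[J]$ for the increment of $Y$ over an interval $J$.

\begin{lem}\label{lem:main}
Let $\Delta_1,\dots,\Delta_r$ be independent branches with scales $s_j$. Let $J\subset(\max s_j,S/2)$ be a compact interval such that every branch with scale in $J$ depends on them. If $a_0\le\min J$, then
$$
Y[J]\ge\int_J\Big(2F'(2a)+n-r+\sum_{j=1}^r\vp_{a_0}(a+s_j)\Big)da .
$$
\end{lem}

\begin{proof}
Fix $\sigma$. Let $\ell\to0$ divide $\sigma$, and tend to zero so slowly that $\delta$, $\log|\Delta_1\wedge\dots\wedge\Delta_r|$ and the errors in the limits $P\to\infty$ above are $o(\ell^2)$. Condition on $\Omega$ and on a most likely value $(\bar\Delta_j)$ of $(\Delta_j)$ at precision $P^{-\ell}$. Entropies now refer to this law $\QQ$. Each $(z,\xi^{i,l})$, and $(z,\xi)$, has law at most $P^{O(\ell)}\PP$, so \eqref{eq:stable} applies.

Write $s_j$ for the value $i\delta$ belonging to $\Delta_j$, in increasing order. Put $V_j=\operatorname{span}(\bar\Delta_1,\dots,\bar\Delta_j)$ and $V=V_r$. Let $a$ run over $J\cap\ell\Z$. By \eqref{eq:markov} and \eqref{eq:stable},
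$$
Z[J]+o(1)\ge\sum_aH(C(a,a)\mid C(a+\ell,a+\ell))=\sum_a(\mathrm I_a+\mathrm{II}_a),
$$
where
\begin{align*}
\mathrm I_a&=H\big(t_{2a},\ x_{a,a}\bmod V\mid C(a+\ell,a+\ell)\big),\\
\mathrm{II}_a&=H\big(x_{a,a}\mid x_{a,a}\bmod V,\ t_{2a},\ C(a+\ell,a+\ell)\big).
\end{align*}

\emph{Step 1: directions transverse to $V$.} If $i\delta\in J$, then $W_i$ is within a small angle of a subspace of $V$. So a plate contains $O(K^{r-j_i})$ tiles with a given position modulo $V$. Expand $\mathrm I_a$ level by level, conditioning in addition on the chain $(\xi,T_{i+1})$, $(\xi,\mathsf B_i)$, $(\xi,\mathsf A_i)$, $(\xi,T_i)$. By \eqref{eq:stable},
$$
\sum_a\mathrm I_a\ge\sum_{i\delta\in J}\big(\tau_i+y_i-(r-j_i)\delta\big)-o(1)\ge\int_J(2F'(2a)+n-r)\,da-o(1).
$$

\emph{Step 2: transport between angular scales.} For a subspace $V'$ put
$$
\mathcal T_{V'}(s)=H\big(x_{a,s}\mid x_{a,s}\bmod V',\ t_{a+s},\ C(a+\ell,s)\big).
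$$
Let $s<s'$. Given $t_{a+s}$ and $\xi_{s'}$, the positions $x_{a,s}$ and $x_{a,s'}$ differ by a known vector. Hence
\begin{equation}\label{eq:transport}
\mathcal T_{V'}(s')\ge\mathcal T_{V'}(s)-\iota_a(s,s'),\qquad \iota_a(s,s')=I\big(C(a,s);\xi_{s'}\mid C(a+\ell,s)\big).
\end{equation}
For the same reason, $\mathrm{II}_a\ge\mathcal T_V(s)-\iota_a(s,s+\sigma)$ if $s\in\sigma\Z$ and $s\le a<s+\sigma$.

The sum $\sum_a\iota_a(s,s')$ telescopes to an increment of $I(z;\xi_{s'}\mid C(a,s))$. In particular it is at most $n(s'-s)$. We apply \eqref{eq:transport} along the grid $\sigma\Z$, refined by the points $s_j+\ell$. The total loss is at most $I_\sigma[J]+O(\sigma)+O(\ell/\sigma)$.

\emph{Step 3: the gain from a branch.} Let $s=s_j+\ell$, and use primes for the cells of the copy defining $\Delta_j$. With $t'$ the left endpoint of $t_{a+s}$,
$$
x_{a,s}-x'_{a,s}=2(t-t')P^{-s_j}\bar\Delta_j+O(P^a).
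$$
So $C'(a,s)$ determines $x_{a,s}\bmod V_j$, $t_{a+s}$ and $C(a+\ell,s)$. Together with $x_{a,s}\bmod V_{j-1}$, it leaves $P^{o(\ell)}$ possibilities for $t_{a+s_j}$. Thus
$$
\mathcal T_{V_j}(s)-\mathcal T_{V_{j-1}}(s)\ge H(t_{b}\mid C'(a,s))-o(\ell),\qquad b=a+s_j .
$$
If $b<2a_0$ and $[b,b+\ell]\subset a_0+[s^*,s^*+\sigma]$ with $s^*\in\sigma\Z$, then $C'(a_0,s^*+\sigma)$ and $t_{b+\ell}$ determine $C'(a,s)$. These terms therefore sum to at least the corresponding part of $L_\sigma(a_0,\cdot)$, up to $O(\ell/\sigma)$. If $b\ge2a_0$, we use instead that the tile $C'(\frac{b+\ell}2,\frac{b+\ell}2)$ determines $C'(a,s)$, and obtain the corresponding sum of the $\tau_i$.

Starting from $\mathcal T_{V_0}=0$, Steps 2 and 3 bound $\sum_a\mathrm{II}_a$ from below. Add Step 1, let $P\to\infty$, and then let $\sigma\to0$.
\end{proof}

\begin{cor}\label{cor:main}
For any $r\ge0$ independent branches with scales $s_j$, and almost every $a<S/2$ larger than $a_0$ and all $s_j$,
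\begin{equation}\label{eq:K}
Y'(a)\ge2F'(2a)+n-k(a)+\sum_{j\le r}\vp_{a_0}(a+s_j)+(k(a)-r)\vp(2a).
\end{equation}
\end{cor}

\begin{proof}
Cut the range of $a$ into intervals $[a_1,a_1+\eps)$. The rank of the given branches together with those of scale in $[a_1,a]$ is nondecreasing in $a$, and is at most $k(a)$. On each interval where it is constant, complete the given branches to a basis using scales near the left end or earlier in $[a_1,a]$, and apply Lemma \ref{lem:main}. Using fewer than $k(a)$ branches only helps, since $\vp\le1$. Each added scale $s(a)$ is within $\eps$ of $a$ and takes $O(1)$ values per interval. So $\vp(a+s(a))\to\vp(2a)$ in $L^1$ as $\eps\to0$.
\end{proof}

\section{Near-Extremizers}\label{sec:extremal}

\subsection{The sharp exponent}
Put $\kappa_j=\inf\{s:k(s)\ge j\}$, or $S/2$ if there is no such $s$. In this subsection $m$ denotes the nondecreasing function $m(b)=k(b/2)+1$. Put
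$$
G(b)=b-F(b),\qquad D(b)=2\gamma+\int_0^b\big((m+1)G'-1\big).
$$
By \eqref{eq:K} with $r=0$,
\begin{equation}\label{eq:D}
Y(b/2)\ge\frac12\int_0^b\big(n+1-m+(m+1)F'\big).
\end{equation}
Comparing with \eqref{eq:basic} and \eqref{eq:Y}, we get
\begin{equation}\label{eq:dim}
0\le\int_{b/2}^b(1-\vp_{b/2})\le\tfrac12D(b).
\end{equation}

Let $m_0$ be the largest optimal integer, so that $\Gamma=(m_0+1)(\frac{m_0}2+\vartheta)$ with $0\le\vartheta<1$. Put
$$
j_1=\lceil\Gamma\rceil-1,\quad b_0=2\kappa_{m_0},\quad b_1=2\kappa_{j_1},\quad
e_j=\frac{n+j}2-\frac{\Gamma j}{j+1}\ge0,\quad\omega_j=\frac\Gamma{j+1}-\frac12 .
$$
Choose $b_*\in[b_0,b_1]$ such that $\Phi(b)=\int_{b_*}^b(mG'-1)$ is nonnegative on $[b_0,b_1]$. Use \eqref{eq:D} up to $a=b_*/2$. Beyond that point use \eqref{eq:K} with $a_0=b_*/2$, $r=k(a)$ and $s_j\downarrow\kappa_j$. This gives
\begin{equation}\label{eq:LP}
H_*-\Gamma F(S)\ge\int_0^{b_1}\Big((\Gamma-m)G'-\Gamma+\frac{n+1+m}2\Big)+\sum_{2\kappa_j\le b_*}\Psi_j+\mathcal R,
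\end{equation}
where
\begin{gather*}
\Psi_j=\int_{b_*/2+\kappa_j}^{b_*}\vp_{b_*/2}-\frac12\int_{2\kappa_j}^{b_*}F',\\
\mathcal R=\int_{b_1}^S\Big((m-\Gamma)\vp+(\Gamma-1)(\vp-F')+\frac{n+1-m}2\Big)\ge0 .
\end{gather*}

We have two lower bounds for $\Psi_j$. By \eqref{eq:dim} and $(G-D)'=-\Phi'$,
\begin{equation}\label{eq:psi1}
\Psi_j\ge\tfrac12\big(G(b_0)-G(2\kappa_j)-D(b_0)+\Phi(b_0)\big).
\end{equation}
By $\vp_{b_*/2}\ge F'$,
\begin{equation}\label{eq:psi2}
\Psi_j\ge G(b_*/2+\kappa_j)-\tfrac12G(b_*)-\tfrac12G(2\kappa_j).
\end{equation}
For $j\ge m_0$, insert $G'=(1+\Phi')/m$ in \eqref{eq:psi2}. The nonincreasing term $1/m$ contributes a nonnegative amount. Integrating the other term by parts gives
\begin{equation}\label{eq:psi3}
\Psi_j\ge-\frac{\Phi(2\kappa_j)}{2(j+1)}-\sum_{i>j,\ 2\kappa_i<b_*}\frac{\Phi(2\kappa_i)}{2i(i+1)} .
\end{equation}

Use \eqref{eq:psi1} for $j<m_0$. Adding the terms $\frac12(G(b_0)-G(2\kappa_j))$ turns the integrand of \eqref{eq:LP} on $[0,b_0]$ into $e_m+\omega_mD'$. So this part of the integral, together with these $\Psi_j$, is at least
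\begin{gather*}
\mathcal A-(\Gamma-1)\gamma+\vartheta D(b_0)+\frac{m_0-1}2\Phi(b_0),\\
\mathcal A=\int_0^{b_0}e_m+\sum_{j<m_0}(\omega_j-\omega_{j+1})D(2\kappa_j).
\end{gather*}
Let $\bar m=\min(m,m_0)$. Since $D(b)\ge(2\gamma-b)_+$, $e_{m_0}=0$, and $e_j-\omega_j$ increases with $j$,
\begin{equation}\label{eq:A}
\mathcal A\ge\int_0^{2\gamma}(e_{\bar m}+\omega_1-\omega_{\bar m})\ge2\gamma e_1=(n+1-\Gamma)\gamma .
\end{equation}

If $n\le2$, then $b_0=b_1$. Otherwise the integrand on $[b_0,b_1]$ is $e_{m-1}+(\frac\Gamma m-1)\Phi'$, and its integral is at least
$$
\Big(\frac\Gamma{j_1}-1\Big)\Phi(b_1)-\Big(\frac{m_0}2+\vartheta-1\Big)\Phi(b_0)+\sum_{m_0<i<j_1}\frac{\Gamma\,\Phi(2\kappa_i)}{i(i+1)} .
$$
Use \eqref{eq:psi3} for $j>m_0$. For $j=m_0$, average \eqref{eq:psi1} and \eqref{eq:psi3} with weights $\vartheta$ and $1-\vartheta$. For $m_0<i<j_1$, the negative multiples of $\Phi(2\kappa_i)$ total less than $\frac1{i+1}<\frac\Gamma{i(i+1)}$. Altogether,
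\begin{equation}\label{eq:final}
H_*-\Gamma F(S)+(\Gamma-1)\gamma\ge\mathcal A+\frac{(1-\vartheta)m_0}{2(m_0+1)}\Phi(b_0)+\Big(\frac\Gamma{j_1}-1\Big)\Phi(b_1)+\mathcal R .
\end{equation}
With \eqref{eq:A} this gives $\Gamma(F(S)-\gamma)\le(H_*-\gamma)-(n+1-\Gamma)\gamma$. By \eqref{eq:setup} and Lemma \ref{lem:energy}, Proposition \ref{prop:A}(a) follows.

\subsection{The case of equality}
Now assume the hypotheses of Proposition \ref{prop:A}(b). Since $\Gamma<n+1$, we get $\gamma=0$ and $H_*=\Gamma F(S)=1$, and every term on the right of \eqref{eq:final} vanishes. As $\Phi(b_1)=0$, we may take $b_*=b_1$. All the inequalities used for \eqref{eq:final} are then equalities.

From $\mathcal R=0$ we get $F'=0$ beyond $b_1$, so $F(b_1)>0$. From $\mathcal A=0$ and $e_1>0$ we get $k(s)\ge1$ for $s>0$. Equality in \eqref{eq:D}, together with \eqref{eq:K} and \eqref{eq:basic}, shows that on $[0,b_1/2]$ the function $Y$ is Lipschitz and
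\begin{equation}\label{eq:tight}
F'(2a)=\vp(2a),\quad Y'(a)=n-k(a)+(k(a)+2)\vp(2a),\quad U'(a)\ge k(a)(1-\vp(2a)).
\end{equation}

\begin{lem}\label{lem:rigid}
There is $g\in(0,b_1)$ such that $\vp=0$ on $(0,g)$ and $\vp=1$ on $(g,b_1)$, almost everywhere.
\end{lem}

\begin{proof}
\emph{Step 1: $\vp$ is nondecreasing on $(0,b_1)$.} Let $E_\lambda=\{a<b_1/2:\vp(2a)<\lambda\}$ for $\lambda\le1$. Near a density point $s$ of $E_1$, the function $U$ is not constant. So there are levels with $j_i\ge1$, and hence nonzero branches, with scales arbitrarily close to $s$. Comparing \eqref{eq:K} for $r=1$ with \eqref{eq:tight} gives $\vp(a+s)\le\vp(2a)$ for almost every $a\in(s,b_1/2)$.

By Steinhaus's argument, if $a>s$ is a density point of $E_\lambda$, then $E_\lambda$ contains almost all of a neighborhood of $(s+a)/2$. For $\lambda=1$ this shows that $E_1$ is an interval up to a null set. Its left endpoint is $0$, because $D\ge0$. Then each $E_\lambda$ is an initial interval too.

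\emph{Step 2: $\vp$ takes only the values $0$ and $1$.} Otherwise $\vp$ is continuous at some $2s_0\in(0,b_1)$ with value $\vp_0\in(0,1)$. Put $c=\frac12\min(\vp_0,1-\vp_0)$ and let $\eta$ be small. All scales below are so close to $s_0$ that $|\vp-\vp_0|<\eta$ at their sums. As in Corollary \ref{cor:main}, find a compact interval $J_0$ and earlier independent branches $\Delta_1,\dots,\Delta_r$ on which all branches with scale in $J_0$ depend. Then $1\le r\le k$ on $J_0$. Let $J'$ and $J$ be the first and last thirds of $J_0$. We repeat the proof of Lemma \ref{lem:main} on $J$, with one branch step improved.

We first arrange that
\begin{equation}\label{eq:normal}
H_\QQ(\xi_{s+\ell}\bmod V\mid z,\xi_s)=o(\ell^2),\qquad s=i\delta\in J'.
\end{equation}
On $\Omega$, the copy $\xi^{i,1}$ lies within $P^{-s-c'}$ of $\xi+\operatorname{span}(\Delta_j)$, for some $c'>0$. Given $(z,\xi_s)$, this copy is independent of $\xi$ and the $\Delta_j$. So after removing an event of probability $N/K$, this neighborhood always has $\PP(\cdot\mid z,\xi_s)$-measure at least $1/K$. Once the $\bar\Delta_j$ are fixed, at most $K$ such neighborhoods can be disjoint, and \eqref{eq:normal} follows. We also regularize $\QQ$ for all the variables below.

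Let $\pi_j$ be a unit linear functional that vanishes on $V^\perp$ and on $\bar\Delta_i$ for $i\ne j$. By \eqref{eq:tight} and \eqref{eq:normal}, some $\pi=\pi_j$ satisfies
$$
\sum_{s\in J'\cap\ell^2\Z}H(\pi\xi_{s+\ell^2}\mid z,\xi_s)\ge(1-\vp_0-2\eta)|J'| .
$$
Choose $s$ minimizing the partial sum minus $cs$. It stays away from the right end of $J'$, and
\begin{equation}\label{eq:slope}
H(\pi\xi_{s+\tau}\mid z,\xi_s)\ge c\tau-o(\ell),\qquad0\le\tau\le\ell .
\end{equation}

For $a\in J\cap\ell\Z$, condition on
$\mathcal C=(C(a+\ell,s),\ \xi_{s+\ell}\bmod V,\ x_{a,s+\ell}\bmod V)$.
After rescaling the cell, we have a planar point $\zeta=(t_{a+s},\pi x_{a,s})$ on a line with slope $v=\pi\xi_{s+\ell}$ and intercept $w=\pi x_{a,s+\ell}$, all at precision $P^{-\ell}$. For all but a proportion $o(1)$ of the $a$, the following hold.
\begin{itemize}
\item $\iota_a(s,s+\ell)=o(\ell)$, since these numbers sum to at most $n\ell$. So $\zeta$ and $\xi_{s+\ell}$ have mutual information $o(\ell)$ given $\mathcal C$.
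\item $H(t_{a+s+\ell-\tau}\mid\mathcal C,v,w)\ge\vp_0\tau-2\eta\ell$ for $0\le\tau\le\ell$. This follows from \eqref{eq:stable}, because the tile of length $P^{a+s+\ell}$ determines the conditioning.
\end{itemize}
Put $\mathsf h=H(w\mid v,\mathcal C)$, so that $H(\zeta\mid\mathcal C)=\mathsf h+H(t_{a+s}\mid\mathcal C,v,w)+o(\ell)$. Suppose $\mathsf h\le(1-c)\ell$. By regularity, \eqref{eq:normal}, \eqref{eq:slope} and the two properties above, Theorem \ref{thm:proj} applies with $c/2$ in place of $c$. Here $A$ is the support of $\zeta$, and $A'$ is its support given $v$. We get $\mathsf h\ge\frac12H(\zeta\mid\mathcal C)+\eps\ell-o(\ell)$, where $\eps=\eps(c)\le c$. In either case $\mathsf h\ge(\vp_0+\eps)\ell$, if $\eta\ll\eps$.

With $V'=V\cap\ker\pi$, the first property gives $\mathcal T_V(s+\ell)-\mathcal T_{V'}(s+\ell)\ge\mathsf h-o(\ell)$. Use the $r-1$ branches spanning $V'$ as before, and then use this inequality in place of the last one. We obtain
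$$
Y[J]\ge\big(n-r+(r+2)\vp_0+\eps-C\eta\big)|J|,
$$
which contradicts \eqref{eq:tight}. Finally, $g>0$ because $D\ge0$, and $g<b_1$ because $F(b_1)>0$.
\end{proof}

Thus $G(b)=\min(b,g)$ on $[0,b_1]$. If $b_0<b_1$, then $\Phi(b_0)=\Phi(b_1)$ forces $b_0<g<b_1$. Then \eqref{eq:psi2} gives $\Psi_{m_0}>0$, contradicting equality in \eqref{eq:psi3}. So $b_0=b_1$.

Next, $D$ increases on $[0,g]$, decreases strictly on $[g,b_1]$, and is nonnegative. So it is positive on $(0,b_1)$. Now $\mathcal A=0$ shows that $m(b)$ is a constant optimal integer $m\ge2$ on $(0,b_1)$. Equality in \eqref{eq:psi1} for $j=1$, compared with \eqref{eq:psi2}, gives
$$
0\le D(b_1)=(m+1)g-b_1\le(2g-b_1)_+ .
$$
Hence $g=b_1/(m+1)$.

Put $R=P^{b_1}$. Then $M_R=M^{1+o(1)}$ and $K_R=P^{g/2}$. By \eqref{eq:tight}, $Y(a)=da+(k+2)(a-g/2)_+$ for $a\le b_1/2$. So \eqref{eq:Y} and \eqref{eq:tight} give
\begin{equation}\label{eq:profile}
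h(a)\le da+k(a-g/2)_+\ \ (a\le g),\qquad h(b_1/2)=\frac{nb_1}2,\qquad U(s)\ge ks\ \ (s\le g/2).
\end{equation}
The first bound is \eqref{eq:sparse} for the support of $z$.

\subsection{Finding the slab}
Condition on one cube of side $R$, rescale it to unit size, and put $\vr=R^{-1/2}$. The point and the line determine a $\vr$-cube $Q$ and a $\vr$-tube $T$. By \eqref{eq:profile}, Lemma \ref{lem:rigid} and regularity,
\begin{equation}\label{eq:config}
\#\{Q\}\lessapprox\vr^{-m},\qquad\PP(Q\mid T)\lessapprox\vr,\qquad\PP(\xi\in B_r\mid Q)\lessapprox r^k\quad(r\ge\sigma:=1/K_R).
\end{equation}
To \emph{refine} means to condition on an event of probability $\gtrapprox1$ and regularize. This preserves \eqref{eq:config}.

Let $W_j(Q)$ be the expected wedge of $j+1$ independent directions given $Q$. Theorem \ref{thm:kak}, with $H_T=\PP(T)$, shows that if $Q$ takes $N_0$ values and $\PP(Q\mid T)\lessapprox1/L$, then
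\begin{equation}\label{eq:wedge}
W_j(Q)\lessapprox N_0L^{-j-1}\quad\text{with probability at least }1/2 .
\end{equation}
By the last bound in \eqref{eq:config}, $m$ independent directions have wedge $\gtrapprox1$ with probability $1-o(1)$. By \eqref{eq:wedge}, $W_m(Q)\lessapprox\vr$. So after refining, all directions at $Q$ are within $\lessapprox\vr$ of an $m$-dimensional subspace $\Pi_Q$.

Suppose that all tubes lie within $\lessapprox\rho$ of an $m$-plane $\Pi$, as they do for $\rho=1$. Let $\rho'=\max(\sigma\rho,\vr)$, and tile space by plates parallel to $\Pi$, of side $\sigma$ and thickness $\rho'$. A tube meets $\lessapprox1/\sigma$ plates. Refine, and apply \eqref{eq:wedge} with $j=k$, conditionally on the plate. It shows that each occupied plate contains $\gtrapprox(\sigma/\vr)^m$ cubes $Q$.

Now fix one cube $Q_0$. The tubes through it have $\gtrapprox\sigma^{-k}$ directions that are $\sigma$-separated. Each of these tubes meets $\gtrapprox1/\sigma$ occupied plates at distance $\gtrapprox1$ from $Q_0$. Together they meet $\gtrapprox\sigma^{-m}$ occupied plates. Since $\Pi_{Q_0}$ makes an angle $\lessapprox\rho$ with $\Pi$, these plates lie within $\lessapprox\rho'$ of $Q_0+\Pi_{Q_0}$. This slab therefore contains $\gtrapprox\vr^{-m}$ cubes, and we may refine to it. By \eqref{eq:config}, all remaining tubes lie within $\lessapprox\rho'$ of the new plane.

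After $m+1$ steps we reach $\rho=\vr$. We then have an $(R,o(1))$-slab containing $\gtrapprox R^{m/2}$ cubes $Q$, each of mass $\gtrapprox R^{n/2}$. The remaining frequencies lie within $R^{-1/2+o(1)}$ of the corresponding $\Xi$, and within $R^{-1/2}$ of $\supp f$. By \eqref{eq:config} they are not within $2R^{-\eps}$ of a $(k-1)$-plane. This proves Proposition \ref{prop:A}(b). \qed

\section{Flat Measures}\label{sec:flat}

\subsection{The normal variables}

\begin{lem}\label{lem:normal}
Let $0\le\rho\lesssim1$ on $\R^d\times\R$, with $\int_{B_r}\rho(y,t)\,dy\lesssim r^{d-1}$ for all $t$ and all balls. Put $1/s=1-m\beta$. Then, for the extension operator on $\R^{d+1}$,
$$
\|\rho^{1/p-1/q}Ef\|_{L^{2s}_tL^p_y}\lesssim\|f\|_2 .
$$
\end{lem}

\begin{proof}
Put $1-2/p_2=\beta_2=1/(\Gamma-k)$ and $a=1-(d+2)\beta_2/2$. With $\theta=1-k\beta$ we have $\theta a=\frac1p-\frac1q$, $\frac1p=\frac{1-\theta}2+\frac\theta{p_2}$ and $\frac1{2s}=\frac\theta{p_2}$. By H\"older's inequality and conservation of mass, it suffices to prove $\|\rho^aEf\|_{p_2}\lesssim\|f\|_2$.

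Let $A\subset\{\rho\sim1/w\}$ with $|A|\le Nw^{d+2}$. We claim that
\begin{equation}\label{eq:level}
\int_A|Ef|^2\lesssim w^2N^{2/(d+2)}\|f\|_2^2,\qquad\int_A|Ef|^2\lesssim_\eps w^2N^{1/\Gamma_d+\eps}\|f\|_2^2\quad(N\ge1).
\end{equation}
The first bound is the Strichartz estimate. For the second, use the Whitney decomposition \cite{TVV} down to caps of side $\Lambda/w$, where $\Lambda=\min(w,N^C)$. By the rescaled bilinear estimate, at an exponent slightly below $(d+2)/d$, pairs at separation $\Lambda'/w$ contribute $O(w^2N\Lambda'^{-c})$. These terms sum acceptably over $\Lambda'\ge N^C$. Now rescale each remaining cap to unit size. If $\tilde A$ is the image of $A$, then $\Lambda^{-1}1_{\tilde A}$ is $d$-dimensional with mass at most $N\Lambda^{d+1}$. Proposition \ref{prop:A}(a) in dimension $d$ gives the claim.

If $\beta_2=2/(d+2)$, the required estimate is that of Strichartz. Otherwise $1/\Gamma_d<\beta_2<2/(d+2)$ by \eqref{eq:num}. Let $\|h\|_{p_2'}=1$. Split it into pieces $h_{w,j}$, supported in subsets of $\{\rho\sim1/w\}$ of measure at most $2^jw^{d+2}$, with $|h_{w,j}|\le c_{w,j}(2^jw^{d+2})^{-1/p_2'}$ and $\sum c_{w,j}^{p_2'}\lesssim1$. By \eqref{eq:level}, $\phi_{w,j}=E^*(\rho^ah_{w,j})/c_{w,j}$ has norm $O(2^{-c|j|})$. For $w<w'$ and any $\tau>0$,
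$$
|\langle\phi_{w,j},\phi_{w',j}\rangle|\lesssim2^{C|j|}\big((ww'/\tau)^{d/2}+\tau^{1/2}/w'\big).
$$
The first term is the dispersive bound for time separations above $\tau$. For the second, work on intervals of length $\tau$, using the dual Strichartz estimate for one factor and the $L^1_tL^2_y$ bound for the other. Take $\tau=w^{1/2}w'^{3/2}$. Schur's test in $w$, followed by summation in $j$, finishes the proof.
\end{proof}

\subsection{Small scales}
Fix $\eta_0\ll\eta_1\ll\eps\ll\eps_1\ll1$, and put
$$
K=K_R,\qquad r=R^\eps,\qquad r_1=R^{\eps_1},\qquad\alpha=m\beta<1,\qquad e(\xi)=(-2\xi,1)\in\R^m .
$$
Let $\langle v\rangle_\vr$ be the convolution in $x\in\R^k$ of $|v|^2$ with the Gaussian of mass $1$ and variance $\vr^2$. Let $\sum_\sigma\psi_\sigma^2=1$ be a smooth partition adapted to the cubes $\sigma\subset\R^k$ of side $1/r$. In $\R^{k+1}$, the letters $Q$, $D$, $G$ denote dyadic cubes of sides $rK^2$, $K^2/r^4$, $r$.

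\begin{lem}\label{lem:HM}
Let $w\ge0$ on $\R^{k+1}$ satisfy
\begin{equation}\label{eq:slice}
w(B_\vr)\lesssim\min\{\vr^k,\ R^{2\eta_0}(1+\vr/K)^k\},\qquad1\le\vr\le K^2 .
\end{equation}
Let $A\in SL_m(\R)$ with $\|A\|\le R^{C\eta_1}$, and put $a_\sigma=|Ae(c(\sigma))|^\alpha$. Let $|Ef|\ge\lambda$ on $X\subset Q$, where $\|f\|_2\le R^C\lambda$. Let $g\le R^{C\eta_1}\lambda^2K^{-k}$, and suppose that each $D$ meeting $X$ contains a point $z_D$ with
\begin{equation}\label{eq:nobump}
\sum_\sigma a_\sigma\langle E(\psi_\sigma f)\rangle_\vr(z_D)\le g\qquad\text{for dyadic }K^2/r^4\le\vr\le rK^2 .
\end{equation}
Then $w(X)\lesssim\big((g/\lambda^2)^{q/2}+r^{-1/4}R^{-1/2}\big)|Q|$.
\end{lem}

\begin{proof}
Sort the cubes $G$ by the dyadic size $\omega$ of $w(X\cap G)$. The sizes $\omega\le1/R$ are absorbed by the error term, and $\omega\lesssim R^{2\eta_0}$. Restrict $X$ to one value of $\omega$. For a set $B$ put
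$$
\phi_B(\xi)=\int_{X\cap B}e^{-i(x\cdot\xi+t|\xi|^2)}\frac{Ef}{|Ef|}\,w\,dx\,dt .
$$
Write $\|\cdot\|_*$ for the $L^2$ norm with weight $|Ae(\xi)|^{-\alpha}$, smoothly cut off to the frequency ball. This weight is comparable to $a_\sigma^{-1}$ on $2\sigma$.

\emph{Step 1: a single cube $G$.} By \eqref{eq:num}, choose $p_1>p(k)$ with $\beta_1:=1-p_1/q>\beta$. The set $\{\xi:|Ae(\xi)|\le2^j\}$ has measure $\lesssim\min(1,2^{jm})$ in the frequency ball. From $|\phi_G|\lesssim\omega$ and Proposition \ref{prop:A}(a) in dimension $k$,
$$
\|\phi_G\|_*\lesssim\mathsf n:=\sum_{j\in\Z}2^{-j\alpha/2}\min\big\{\omega\min(1,2^{jm/2}),\ \omega^{1/p_1'}\big\}\lesssim\omega .
$$
By Minkowski's inequality, summing over dyadic $\omega$,
\begin{equation}\label{eq:sumomega}
\Big(\sum_\omega\omega(\mathsf n/\omega)^q\Big)^{1/q}\lesssim\sum_j2^{-j\alpha/2}\min(1,2^{jm})^{\beta_1/2}\lesssim1 .
\end{equation}
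Let $(x_G,t_G)$ be the center of $G$, and put
$$
\mathsf m_{G,\sigma}=\sum_{|\gamma|\le k}r^{-|\gamma|}\big\|\partial^\gamma\big(e^{i(x_G\cdot\xi+t_G|\xi|^2)}\phi_G\big)\big\|_{L^2(2\sigma)},\qquad\mathsf m_{D,\sigma}=\sum_{G\subset D}\mathsf m_{G,\sigma}.
$$
The normalized derivatives only insert bounded factors, so $\sum_\sigma a_\sigma^{-1}\mathsf m_{G,\sigma}^2\lesssim\mathsf n^2$. At time $t_G$, the wave $E(\psi_\sigma\phi_G)$ has $L^1$ norm $O(r^{k/2}\mathsf m_{G,\sigma})$. Hence, for non-adjacent $D,D'$ at distance $\sim t$,
\begin{equation}\label{eq:disp}
|\langle\psi_\sigma\phi_D,\psi_\sigma\phi_{D'}\rangle|\lesssim(r^2/t)^{k/2}\mathsf m_{D,\sigma}\mathsf m_{D',\sigma}.
\end{equation}
If $t\ge K^2/r^3$, the left side is negligible unless $D$ and $D'$ lie in a common member of a boundedly overlapping family $\mathcal U_t$ of tubes, of width $Ct/r$, length $Ct$ and direction $e(c(\sigma))$.

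\emph{Step 2: intermediate distances.} For a small constant $c$, put
$$
t_0\sim\min\Big\{rK^2,\ c\Big(\frac{\lambda^2\omega^2}{g\,\mathsf n^2}\Big)^{2/k}\Big\}\ge R^{-C\eta_1}K^2 .
$$
Restrict $X$ to one cube of side $t_0$, containing $N$ of the cubes $G$. Let $\mathsf G_\sigma$ be the sum of $|\langle\psi_\sigma\phi_D,\psi_\sigma\phi_{D'}\rangle|$ over all pairs, and $\mathsf N_\sigma$ the sum over pairs at distance at most $K^2/r^3$. We claim that
\begin{equation}\label{eq:near}
\sum_\sigma a_\sigma^{-1}\mathsf N_\sigma\lesssim N\mathsf n^2+r^{-1/3}N\omega .
\end{equation}
Equal and adjacent pairs contribute $O(\sum_D\|\phi_D\|_*^2)$. The kernel of $\|\cdot\|_*^2$ is $O(R^{C\eta_1}|z|^{-k/2})$, and $t^{-k/2}(1+t/K)^k\lesssim r^{-k/2}$ for $r\le t\lesssim K^2/r^4$. By \eqref{eq:slice}, these pairs therefore contribute $O(\sum_G\|\phi_G\|_*^2+r^{-1/3}N\omega)$. For the other pairs use \eqref{eq:disp}, \eqref{eq:slice}, and $(r^2/t)^{k/2}(t/K)^k\le r^{-k/2}$.

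\emph{Step 3: long distances.} Let $t$ run over the dyadic numbers in $[K^2/r^3,t_0]$, and put
$$
\mathsf b_{D,\sigma}=|\langle\psi_\sigma f,\psi_\sigma\phi_D\rangle|,\qquad g_{D,\sigma}=\sum_t(t/t_0)^{k/4}\langle E(\psi_\sigma f)\rangle_{t/r}(z_D).
$$
By \eqref{eq:nobump}, $\sum_\sigma a_\sigma g_{D,\sigma}\lesssim g$. Call $(D,\sigma)$ \emph{high} if $\mathsf b_{D,\sigma}^2>C_0t_0^{k/2}g_{D,\sigma}\mathsf m_{D,\sigma}^2$. By Cauchy--Schwarz, the other pairs contribute $O((t_0^{k/2}g)^{1/2}N\mathsf n)$ to $\sum\mathsf b_{D,\sigma}$.

Fix $\sigma$ and keep only the high $D$, also in $\mathsf G_\sigma$. For $U\in\mathcal U_t$, let $\mathsf G_\sigma(U)$ be the part of $\mathsf G_\sigma$ with $D,D'\subset U$. The waves $E(\psi_\sigma\phi_D)$ with $D\subset U$ are confined to $CU$ during the time span of $U$. So Cauchy--Schwarz on a cross-section gives
$$
\Big(\sum_{D\subset U}\mathsf b_{D,\sigma}\Big)^2\lesssim(t/r)^k(t_0/t)^{k/4}\Big(\min_{D\subset U}g_{D,\sigma}\Big)\mathsf G_\sigma(U).
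$$
As the pairs are high,
$$
(r^2/t)^{k/2}\Big(\sum_{D\subset U}\mathsf m_{D,\sigma}\Big)^2\lesssim C_0^{-1}(t/t_0)^{k/4}\mathsf G_\sigma(U).
$$
Sum over $U$ and $t$ and use \eqref{eq:disp}. This gives $\mathsf G_\sigma\le\mathsf N_\sigma+O(C_0^{-1})\mathsf G_\sigma$, so $\mathsf G_\sigma\le2\mathsf N_\sigma$ for large $C_0$.

Now apply Cauchy--Schwarz on the whole cube, and then in $\sigma$. By \eqref{eq:nobump} and \eqref{eq:near},
$$
\lambda N\omega\lesssim\sum_{D,\sigma}\mathsf b_{D,\sigma}\lesssim(t_0^kg)^{1/2}(N\mathsf n^2+r^{-1/3}N\omega)^{1/2}+(t_0^{k/2}g)^{1/2}N\mathsf n .
$$
The last term is absorbed, by the choice of $t_0$. Therefore
$$
\frac{N\omega}{t_0^{k+1}}\lesssim\frac g{\lambda^2t_0}\Big(\frac{\mathsf n^2}\omega+r^{-1/3}\Big)\lesssim\omega\Big(\frac{\mathsf n}\omega\Big)^q\Big(\frac g{\lambda^2}\Big)^{q/2}+R^{C\eta_1}r^{-1/3}K^{-k-2}.
$$
Since $K^{k+2}=R^{1/2}$, summing over $\omega$ by \eqref{eq:sumomega} proves the lemma.
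\end{proof}

\subsection{Proof of Proposition \ref{prop:B}}
After a Galilean transformation, a rotation and a translation, $\Xi=\R^k\times\{0\}$ and $|t|\le R^{1+\eta_0}$ on $\supp\mu$. Use coordinates $(x,y,t)\in\R^k\times\R^d\times\R$ and frequencies $(\xi,\zeta)$. Put
$$
u=Ef,\quad M=M_R,\quad\lambda_0=M^{-1/p},\quad g_0=\lambda_0^2K^{-k},\quad\mathcal V=R^{1/2}M=R/g_0 .
$$

\subsubsection{Reductions}
The function $|u|$ is locally constant on boxes of side $1$ in $(x,t)$ and $R^{1/2-\eta_0}$ in $y$. So we may replace $\mu$ and $h\mu$ by their averages $w$ and $\tilde hw$ over such a box, treating the tails as translates of $u$. This increases neither the $L^{p'}$ norm nor the supremum of $h$. The weight $w$ is $n$-dimensional, and each slice $w(\cdot,y,\cdot)$ satisfies \eqref{eq:slice}. Its support lies in $R^{\eta_0}$ slabs of total volume $R^{C\eta_0}\mathcal V$.

Call a set \emph{small} if its $w$-measure is $O(R^{-\eta_1/2}M)$. By Proposition \ref{prop:A}(a), a small set contributes $O(R^{-\eta_0})$ to $\int|u|\tilde hw$. By \eqref{eq:slice}, a set is small if its slices are unions of $K^2$-cubes and its volume is at most $R^{C\eta_0-\eta_1}\mathcal V$. It is also small if its slices are unions of cubes $D$ and its volume is at most $r_1^{-1/4}\mathcal V$.

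The set $\{|u|>R^{\eta_1}\lambda_0\}$ is small by Proposition \ref{prop:A}(a), and $\{|u|<R^{-\eta_1}\lambda_0\}$ contributes $O(R^{-\eta_0})$. It therefore suffices to prove $\int_X|u|^pw\lesssim1$, where $X$ is the set $\{R^{-\eta_1}\le|u|/\lambda_0\le R^{\eta_1}\}$ with some small sets removed.

Cut time into intervals $I$ of length $R^{3/4}$, and let $\bar t$ be the left endpoint of the interval containing $t$. Define $v$ as $Ef$, but with the phase $t|\zeta|^2$ replaced by $\bar t|\zeta|^2$. For fixed $y$ and $I$, it is a solution on $\R^{k+1}$. Taylor expansion gives
\begin{equation}\label{eq:taylor}
|u-v|\le\sum_{j\ge1}\frac{R^{3j/4}}{j!}\big|E(|\zeta|^{2j}f)\big| .
\end{equation}
By Proposition \ref{prop:A}(a), we may assume $|v|\sim|u|$ on $X$.

\subsubsection{Large tubes}
Let $L=R^{2/3}$, and let $B$ run over the $L$-cubes of $\R^{k+1}$ that meet the projections of the slabs. Decompose $f$ in $\xi$ at scale $R^{-2/5}$ and in $x$ at scale $L$. We get pieces $f_T$ with $\sum\|f_T\|_2^2\lesssim1$, confined to tubes $T\subset\R^{k+1}$ of width $CL$ and direction $e_T$. To absorb Gaussian tails, we also list each translate of $T$ by $jL$, $j\in\Z^k$, as a tube carrying the function $2^{-|j|}f_T$. Write $T\sim B$ if they meet. Keep only tubes that meet some $B$, including those with $f_T=0$.

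Put $H_T=\|f_T\|_2^2+1/\#\{T\}$. For each $B$, choose $A_B\in SL_m(\R)$ minimizing $S_B=\sum_{T\sim B}H_T|A_Be_T|$; this is the Lewis position \cite{Le}. At the minimum, the unit vectors along $A_Be_T$, weighted by $H_T|A_Be_T|$, have second moment matrix $S_B/m$ times the identity. By the Cauchy--Binet formula, $S_B^m\lesssim\sum H_{T_1}\cdots H_{T_m}|e_{T_1}\wedge\dots\wedge e_{T_m}|$. So Theorem \ref{thm:kak} gives
\begin{equation}\label{eq:SB}
\sum_BS_B^{m/k}\lesssim1 .
\end{equation}

At most $R^{C\eta_0-\eta_1}(R/L)^m$ cubes have $\sum_{T\sim B}H_T>R^{\eta_1}(L/R)^k$. They carry a small set, which we remove. For the other cubes, the constant term in $H_T$ gives $\|A_B\|R^{-C\eta_0}(L/R)^k\lesssim S_B\lesssim R^{\eta_1}(L/R)^k$. Hence $\|A_B^{\pm1}\|\le R^{C\eta_1}$. Define
$$
v_T(y,t)=\|Ef_T(\cdot,y,\bar t)\|_{L^2_x},\qquad\mathcal G_B(y)=L^{-k}\sum_{T\sim B}|A_Be_T|^\alpha v_T(y,t)^2,
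$$
where $t$ is any time in $B$. By conservation of mass, after removing a small set we have $\mathcal G_B(y)\le R^{C\eta_1}g_0$ on $X$.

\subsubsection{Removing concentrated directions}
Split $v=\sum v_\tau$ over the dyadic cubes $\tau$ of side $1/r_1$ in $\xi$. Call $\tau$ \emph{good} for $(Q,y)$ if $\sup_Q\langle v_\tau\rangle_{2rK^2}\le rr_1^{-k}g_0$. The sum over $\tau$ of these suprema has integral $O(R^{1+\eta_0})$. So outside a small set, at most $r^{-1/2}r_1^k$ caps are bad.

Let $\gamma_\tau$ be the weight of Theorem \ref{thm:dec} for $v_\tau$, for each $y$ and $I$. It is locally constant at scale $R^{3/8}\ge K^2$, and $\int\sum\gamma_\tau\lesssim R^{1+\eta_0}$. So we may assume $\sum\gamma_\tau\le r^{1/8}g_0$ on $X$. Also $|v_\tau|$ is locally constant on tubes of volume $r_1^{k+2}$, each of mass $O(R^{2\eta_0})$ by \eqref{eq:slice}. H\"older's inequality and Theorem \ref{thm:dec} give
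$$
\int_X\Big(\sum_\tau|v_\tau|^2\Big)^{q/2}w\le(r^{1/8}g_0)^{2/k}\sum_\tau\int|v_\tau|^q\gamma_\tau^{1-q/2}w\lesssim R^{C\eta_0}r^{\frac1{4k}}r_1^{-k-2}g_0^{q/2}\mathcal V .
$$
Hence $\sum|v_\tau|^2\le r^{1/4}r_1^{-k}\lambda_0^2$ outside a small set. There the bad caps contribute at most $r^{-1/8}\lambda_0$ to $v$. So the sum $v^{Q,y}$ over the good caps has modulus $\sim|u|$ on $X$.

\subsubsection{Intermediate scales}
For dyadic $K^2/r^4\le\vr\le L$ put
$$
\mathsf g_{\tau,\vr}=\min\{\langle v_\tau\rangle_\vr,\ r^{7k}r_1^{-k}g_0\},\qquad\mathsf g_{\sigma,\vr}=\sum_{\tau\subset\sigma}\mathsf g_{\tau,\vr}.
$$
For good $\tau$ and $\vr\le2rK^2$, the truncation is inactive on $Q$. Let $\mathcal S_\vr$ be convolution in $x$ with the Gaussian of variance $3\vr^2$. By concavity of the minimum, $\mathcal S_\vr\mathsf g_{\sigma,\vr}\le\mathsf g_{\sigma,2\vr}$. Therefore
\begin{equation}\label{eq:telescope}
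\mathsf g_{\sigma,\vr}\le\mathsf g_{\sigma,L}+\mathrm{Err}_\sigma,\qquad\mathrm{Err}_\sigma=\sum_{\vr'}|(1-\mathcal S_{\vr'})\mathsf g_{\sigma,\vr'}| .
\end{equation}

Fix $I$, and regard $v_\tau$ as a solution on $3I$. By the continuity equation, the derivative of $\langle v_\tau\rangle_\vr$ along $e(c(\tau))$ has $L^1_{x,y}$ norm $O(\|f_\tau\|_2^2/(r_1\vr))$. The same holds for the truncation $\mathsf g_{\tau,\vr}$. Let $\mathcal A_\tau$ be a smooth average in that direction over time $r_1^{1/2}\vr\le|I|$. Replacing every $\mathsf g_{\tau,\vr}$ by $\mathcal A_\tau\mathsf g_{\tau,\vr}$ costs $O(r_1^{-1/2}R^{1+\eta_0})$ in $L^1$.

Let $\mathsf a_\tau$ be the multiplier of $(1-\mathcal S_\vr)\mathcal A_\tau$. At $x$-frequency of size $\nu$, it decays rapidly unless $c(\tau)$ lies in a strip of width $(r_1^{1/2}\vr\nu)^{-1}$. Hence
$$
r_1^{-k}\sum_\tau|\mathsf a_\tau|^2\lesssim\min(1,\vr\nu)^4\big((r_1^{1/2}\vr\nu)^{-1}+r_1^{-1}\big)\lesssim r_1^{-1/2}.
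$$
By Plancherel, Cauchy--Schwarz and the truncation, the averaged terms have squared $L^2$ norm $O(r^{7k}r_1^{-1/2}g_0R^{1+\eta_0})$. So the set $\{\sum_\sigma\mathrm{Err}_\sigma>g_0/r\}$ has volume at most $r_1^{-1/4}\mathcal V$.

Remove the cubes $D$, in each slice, that are contained in this set. Every remaining $D$ has a point $z_D$ outside it. Let $D\subset Q\subset B$. By local orthogonality, $\sum_\sigma a_\sigma\mathsf g_{\sigma,L}\lesssim\mathcal G_B(y)$ on $B$. By local orthogonality again and \eqref{eq:telescope}, the datum of $v^{Q,y}$ satisfies \eqref{eq:nobump} with $A=A_B$ and $g\lesssim\mathcal G_B(y)+r^{-1/2}g_0$.

\subsubsection{Conclusion}
Let $\rho_B(y)$ be the average of $w(\cdot,y,\cdot)$ over $B$. Apply Lemma \ref{lem:HM} and sum over $Q\subset B$. In the slice at $y$, the set $X\cap B\cap\{|u|\sim\lambda\}$ has mass at most
$$
C|B|\Big(\min\{\rho_B(y),(\mathcal G_B(y)/\lambda^2)^{q/2}\}+r^{-1/4}R^{-1/2}\Big).
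$$
Multiply by $\lambda^p$ and sum over dyadic $\lambda$. Since $p<q$,
\begin{equation}\label{eq:reduced}
\int_X|u|^pw\lesssim1+\sum_B|B|\int\rho_B(y)^{1-p/q}\mathcal G_B(y)^{p/2}dy .
\end{equation}

We have $\int_{B_\vr}\rho_B\,dy\lesssim\vr^{d-1}$ for all balls in $\R^d$. For $\vr\le L$ this follows from the ball condition. For $\vr>L$ it follows from $\int\rho_B\le R^{(d-1)/2+C\eta_0}$ and $d\ge2$. Let $\rho_T(y,t)$ be the sum of $\rho_B(y)$ over the $O(1)$ cubes $B\sim T$ whose time interval contains $t$, and put
$$
h_T(t)=\big\|\rho_T(\cdot,t)^{1/p-1/q}v_T(\cdot,t)\big\|_{L^p_y}^2,\qquad s=\frac1{1-\alpha}.
$$
Apply Lemma \ref{lem:normal} for each $\xi$, together with Plancherel in $x$ and Minkowski's inequality. The expansion used in \eqref{eq:taylor} passes from $t$ to $\bar t$. We obtain $\int h_T^s\,dt\lesssim H_T^s$.

For any $t$ in the time interval of $B$, the Minkowski and H\"older inequalities give
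$$
\Big(\int\rho_B^{1-p/q}\mathcal G_B^{p/2}dy\Big)^{2/p}\le L^{-k}\sum_{T\sim B}|A_Be_T|^\alpha h_T(t)\le L^{-k}S_B^\alpha\Big(\sum_{T\sim B}H_T^{1-s}h_T(t)^s\Big)^{1-\alpha}.
$$
Choose $t$ so that the last sum is at most its average $S_B'$. Then $\sum_BS_B'\lesssim L^{-1}\sum_TH_T\lesssim L^{-1}$. Since $\frac2p=\frac{\alpha k}m+(1-\alpha)$, H\"older's inequality and \eqref{eq:SB} bound the sum in \eqref{eq:reduced} by a constant times
$$
L^m\big(L^{-k}L^{-(1-\alpha)}\big)^{p/2}=L^{m-m(1-\beta)p/2}=1 .
$$
This proves Proposition \ref{prop:B}, and with it Theorems \ref{thm:ext} and \ref{thm:main}. \qed

\end{document}
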